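\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\tH}{\widetilde{H}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[Smooth $4$-Manifolds Covered by $S^3\times\R$]{Geometrization up to Homotopy of Smooth $4$-Manifolds Covered by $S^3\times\R$}
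\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed orientable smooth $4$-manifold whose universal cover is homotopy equivalent to $S^3$ is homotopy equivalent to the mapping torus of an isometry of a spherical space form, and has the same $\rho$-invariant. This fails for topological manifolds. The proof counts instantons of charge one on the universal cover that are invariant under a finite group. Localization gives such counts only modulo a prime. We obtain them exactly from moduli spaces of charge two, with structure group $Sp(2)$ and with a twisted form of $SU(4)$. As an application, we exhibit Poincar\'e complexes with geometric fundamental group that carry no smooth structure.
\end{abstract}

\maketitle

\section{Introduction}

The Casson-Seiberg-Witten invariant of Mrowka-Ruberman-Saveliev \cite{MRS}, and Ma's surgery formula for it \cite{Ma}, grew out of a basic question. If a smooth $4$-manifold looks homotopically like a spherical $3$-manifold times a circle, must its cross-sections have the invariants of that $3$-manifold? Surgery theory predicts that they need not. When the fundamental group has torsion, the invariants at stake include the $k$-invariant and the Atiyah-Singer $\rho$-invariant of the cross-section. The latter is a close relative of the Tristram-Levine signatures in Ma's formula for mapping tori. In this paper we show that both are always those of a spherical space form.

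We first describe the setting. Let $M$ be a closed connected $4$-manifold with
\begin{equation}\label{hyp}
\chi(M)=0,\qquad \pi_1(M)=G\rtimes_\theta\Z,\qquad G \text{ finite}.
\end{equation}
The universal cover $Z$ of $M$ is homeomorphic to $S^3\times\R$. Conversely, every closed orientable $4$-manifold whose universal cover is homotopy equivalent to $S^3$ satisfies \eqref{hyp}; see \cite[Chapter 11]{Hi}. The free action of $G$ on a cross-section of $Z$ defines a class function $\rho_M$ on $G\setminus\{1\}$.

A homomorphism $\varphi:G\to SO(4)$ is \emph{fixed-point free} if $G$ acts freely on $S^3$ through $\varphi$. We write $\rho_\varphi$ for the $\rho$-invariant of this action. The examples of \eqref{hyp} that carry the geometry $S^3\times\mathbb{E}^1$ are the mapping tori of isometries of the space forms $S^3/\varphi(G)$.

\begin{thm}\label{Main}
Let $M$ be a closed smooth $4$-manifold satisfying \eqref{hyp}, and orient its universal cover. There is a fixed-point free homomorphism $\varphi:G\to SO(4)$, unique up to conjugacy, with
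\[
\rho_M=\rho_\varphi .
\]
Moreover $\theta$ is induced by an isometry of $S^3/\varphi(G)$ whose mapping torus is homotopy equivalent to $M$.
\end{thm}

Thus a Poincar\'e complex satisfying \eqref{hyp} is homotopy equivalent to a smooth manifold if and only if it is homotopy equivalent to a geometric one.

The topological situation is different. Surgery theory excludes many groups $G$ but not all of Milnor's groups $Q(8n,k,l)$; see Hambleton-Madsen \cite{HM}, the survey \cite{Ha}, and \cite[Chapter 11]{Hi}. Some of these, such as $Q(24,313,1)$, act freely on homology $3$-spheres. By Freedman's work they then occur in \eqref{hyp} for topological manifolds \cite{KS}, \cite[Chapter 11]{Hi}. Non-linear $\rho$-invariants occur topologically already for $G=\Z/2$ \cite{JK}.

Theorem \ref{Main} restricts each of the three ingredients of the homotopy type: the $k$-invariant, the monodromy, and the group.

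\begin{cor}\label{Cor1}\hfill
\begin{enumerate}
\item[\upshape(i)] Let $G$ be the binary tetrahedral group, and let $P$ be the $3$-dimensional Swan complex whose $k$-invariant in $H^4(G;\Z)=\Z/24$ is $7$ times that of $S^3/G$. Every nontrivial connected cover of $P$ is homotopy equivalent to a spherical space form, but $S^1\times P$ is not homotopy equivalent to a closed smooth manifold.
\item[\upshape(ii)] Let $u^2\equiv\pm1$ and $u\not\equiv\pm1 \pmod m$. Up to homotopy equivalence there is exactly one closed smooth $4$-manifold with Euler characteristic zero and fundamental group $\Z/m\rtimes_u\Z$. It is a mapping torus of the lens space $L(m,u)$.
\item[\upshape(iii)] If $G$ has no fixed-point free representation in $SO(4)$, then no topological manifold satisfying \eqref{hyp} is homotopy equivalent to a closed smooth one.
\end{enumerate}
\end{cor}

The proof does not use the Ricci flow. Applied to a product, it therefore gives a gauge-theoretic proof of the following part of Perelman's theorem.

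\begin{cor}\label{Cor2}
A closed $3$-manifold with finite fundamental group is homotopy equivalent to a spherical space form with the same $\rho$-invariant.
\end{cor}

\begin{rem}
Compactness is essential: every open $4$-manifold is smoothable \cite{FQ}, so $Z/G$ can be smoothed in all the topological examples. We do not prove that $M$ is homeomorphic to the mapping torus, and we make no claim about Rohlin invariants. If the fundamental group of a non-orientable manifold exchanges the two ends of $S^3\times\R$, Theorem \ref{Main} applies only to a double cover.
\end{rem}

The idea of the proof is to find a center for the action. On $\R\times S^3$ the basic instanton is invariant under $SO(4)$, and its flat limits are the two half-spin representations. We look for an instanton of charge one on $Z$ that is invariant under a subgroup of $G$, and read off $\varphi$ from its limits.

The analysis on $Z$ is due to Taubes \cite{T}. Equivariant versions of Donaldson's moduli space \cite{D1} were developed in \cite{FS,Fu,BKS,Au,BM,HL}, and Chen-Kwasik-Schultz \cite{CKS} suggested using gauge theory on a related smoothing problem for Milnor's groups. Fixed-point arguments of this kind work one prime at a time, whereas $G$ involves several primes.

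We add two tools. The first is a cobordism of higher rank, which shows that only linear $\rho$-invariants contribute to the fixed-point formula. It is modeled on the use of links of reducibles in \cite{D1,PT,FL}. The second is a pair of quadratic relations among the numbers $n$ of invariant instantons. For cyclic groups the relation is $n^2=\pm n$. It was suggested by the description of the diagonal of a moduli space of sheaves by extensions \cite{ES,Be}. A variant with antilinear symmetries determines the count for the quaternion group. That variant is what detects the complex in Corollary \ref{Cor1}(i), which no proper subgroup can see.

\subsection{Outline}
Section \ref{Pre} recalls the $\rho$-invariant and instantons on periodic manifolds, and explains how we count without transversality. Section \ref{IndSec} computes the equivariant index by excision. Section \ref{One} treats charge one and proves an induction step modulo a prime. Section \ref{Two} proves the quadratic relations. Section \ref{Pf} proves Theorem \ref{Main}, and Section \ref{App} proves the corollaries. The appendix contains the gluing theorem used in Section \ref{Two}.

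\section{Preliminaries}\label{Pre}

\subsection{The Universal Cover and its $\rho$-Invariant}
Let $M$ be as in Theorem \ref{Main}. Choose a central, orientation-preserving element $t\in\pi_1(M)$ of infinite order. Then $X=Z/\langle t\rangle$ has fundamental group $\Z$ and Euler characteristic zero. So it is homeomorphic to $S^1\times S^3$ \cite[Theorem 10.7A]{FQ}, and the ends of $Z$ are admissible periodic ends in the sense of \cite{T}.

Lift a metric from $M$. Fix a smooth $G$-invariant function $f:Z\to\R$ with $f\circ t=f+1$ and with $0$ a regular value. Put $Y=f^{-1}(0)$, oriented as the boundary of $\{f\le0\}$.

We use the following fact \cite{Br}. If a finite group acts freely on a finite-dimensional complex with finitely generated integral homology, then every nontrivial element has Lefschetz number zero. In particular $G$ acts trivially on $H_3(Z)$. Since $G$ preserves the ends, it preserves the orientation. It has periodic cohomology of period dividing $4$.

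For some $m>0$, the union of $m$ copies of $Y$ bounds a compact oriented free $G$-manifold $D$. Following \cite{AS}, set
\[
\rho_M(g)=\tfrac1m\sign(g,D),\qquad g\ne1 .
\]
This is independent of $D$ by the $G$-signature theorem. It is independent of the cross-section because the intersection form of $Z$ vanishes. We abbreviate it to $\rho$.

\subsection{Invariant Instantons}\label{Inv}
Let $H\subset G$ be a subgroup and $\tH$ a central extension of $H$ by $\{\pm1\}$. An \emph{$\tH$-bundle} is a Hermitian bundle $B\to Z$ with structure group $K=U(r)$, $SU(r)$ or $Sp(r)$, together with an action of $\tH$ preserving this structure. The action covers that of $H$, and $-1$ acts as $-1$. In one case in Section \ref{Two}, some elements will act antilinearly.

Near the two ends, $B$ is identified with $Z\times\beta_-$ and $Z\times\beta_+$ for representations $\beta_\pm$, called its \emph{limits}. Let $\Gamma(\beta)$ be the centralizer of $\beta$ in $K$, and put $\Gamma_\pm=\Gamma(\beta_\pm)$. Connections and gauge transformations are always $\tH$-invariant.

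We use the Sobolev spaces $L^6_{j,\delta}$ with weight $e^{\delta|f|}$, for a small $\delta>0$. Connections differ from the product connection on the ends by an element of $L^6_{1,\delta}$. Dividing by the gauge transformations $u$ with $u-1\in L^6_{2,\delta}$ gives the \emph{framed} configuration space, a connected Banach manifold. The group $\Gamma_-\times\Gamma_+$ acts on it, and the quotient is the unframed space.

An \emph{instanton} is a solution of $F_A^+=0$. Its \emph{charge} is $\frac1{8\pi^2}\int_Z\tr(F_A\wedge F_A)$, which is an integer because $H^2_c(Z)=0$. Instantons of charge zero are flat and have isomorphic limits. Instantons on line bundles are flat.

We recall the linear theory from \cite[\S\S3, 5]{T}. The weighted complex
\begin{equation}\label{cx}
\Omega^0(B)\xrightarrow{d_A}\Omega^1(B)\xrightarrow{d_A^+}\Omega^+(B)
\end{equation}
is Fredholm. For the trivial line bundle over a connected open manifold whose ends are ends of $Z$, its cohomology groups are $0$, $H^1_c$, and a maximal positive subspace $H^+$ for the intersection form.

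The second cohomology of $X$ vanishes with coefficients in every flat line bundle. So the Fourier-Laplace transform shows that $d^+d^*$ is invertible on $\Omega^+(Z)$, with exponentially decaying Green kernel. Hence $d^+$ has a $G$-equivariant right inverse $P$. For small $\delta$ it is uniformly bounded from $L^6$ to $L^6_1$, with respect to all weights $w(f)$ such that $|(\log w)'|\le2\delta$.

\begin{lem}\label{decay}
For small $\delta$ there are constants $\epsilon,R,C$ with the following property. Let $A$ be an invariant instanton of energy $e<\epsilon$ on $f^{-1}[a,b]$, where $a$ or $b$ may be infinite. On $f^{-1}[a+R,b-R]$ there is an equivariant trivialization with constant action $\beta$, in which the connection form and its first two derivatives are bounded by
\[
C\sqrt e\,\big(e^{-2\delta(f-a)}+e^{-2\delta(b-f)}\big).
\]
\end{lem}

\begin{proof}
Compare \cite[\S10]{T}. Since $Z$ is periodic and simply connected, there is $R_0$ such that each block $f^{-1}[s,s+2]$ lies in one component of its $R_0$-neighborhood and its loops contract there. So Uhlenbeck's local gauges patch to a gauge on the block in which the connection form is bounded by a multiple of the $L^2$ norm of the curvature on the neighborhood.

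In these gauges the energy between two levels is the difference of two Chern-Simons integrals. There is no integer ambiguity, because all the terms are small. Each integral is at most quadratic in the connection form. Thus the energy $e(r)$ on $f^{-1}[a+r,b-r]$ satisfies
\[
e(r)\le C\big(e(r-R_1)-e(r+R_1)\big)
\]
for a fixed $R_1$, and so decays exponentially.

Patch the gauges on successive blocks. The group $\tH$ then acts by gauge transformations whose derivatives satisfy the stated bound. So its action is within that bound of a constant representation $\beta$, and averaging over $\tH$ gives a gauge transformation that makes it equal to $\beta$.
\end{proof}

Uhlenbeck's theorem now gives the usual compactness statement. A sequence of instantons of charge $k$ has a subsequence that converges, after translations, to a chain of instantons and bubbles of total charge $k$. Bubbles come in free $H$-orbits, so \emph{there are no bubbles when $k<|H|$}.

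To fix the position of an instanton we use the function
\[
\mu_A(s)=\frac1{8\pi^2}\int_Z\frac{\tr(F_A\wedge F_A)}{1+e^{f-s}} .
\]
For an instanton of charge $k>0$ it has positive derivative and increases from $0$ to $k$.

\begin{lem}\label{orient}
The determinant line of the deformation complex is orientable over the framed configuration space. Its orientation is preserved by the identity components of $\Gamma_\pm$ and by the scalars in $\Gamma_\pm$.
\end{lem}

\begin{proof}
We follow \cite{D2}. The Lie algebra bundle descends to $Z/H$. It suffices to show that a compactly supported automorphism of it preserves the orientation. By excision, this can be tested on any closed $4$-manifold containing the support over which the bundle extends. Double a compact piece of $Z/H$, and add copies of $\pm\C P^2$ until the result is almost complex. There $d^*+d^+$, coupled to any family of real bundles, has the symbol of a complex linear operator. So its determinant line is orientable.
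\end{proof}

\subsection{Charts and Counts}\label{Charts}
Our moduli spaces are compact. They are defined by $F_A^+=0$ and finitely many further gauge-equivariant equations, and they need not be regular.

Choose a \emph{net}: finitely many points $x_j\in Z/H$, with bump functions $b_j$ supported in small balls around them. Let $o=(o_j)$, where $o_j$ is a Lie algebra valued self-dual form at $x_j$. Extend $o_j$ by radial parallel transport and put $\lambda_A(o)=\sum b_jo_j$. As the net varies, these forms span a dense subspace. So by compactness there is a net for which the equation
\begin{equation}\label{thick}
F_A^+=\lambda_A(o)
\end{equation}
is transverse along the moduli space.

The framed regular solutions $(A,o)$ form a finite-dimensional manifold $U$ with an action of $\Gamma=\Gamma_-\times\Gamma_+$. The vector $o$ and the further equations form an equivariant section $\s$ of a bundle $O\to U$. Its zero set is the framed moduli space. We call $(U,O,\s)$ a \emph{chart}, and we shrink $U$ around the zero set when convenient. The scalars in $\Gamma$ that act trivially are always divided out.

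Suppose that the stabilizers are finite and $\Gamma$ preserves orientations. The \emph{virtual class} is the cap product of the compactly supported Euler class $e(O,\s)$ with the fundamental class of the orbifold $U/\Gamma$. It is independent of the chart and invariant under compact cobordisms \cite{CMS}. In dimension zero it is a rational number, denoted by $\#$. It is an integral class if the action is free, and is defined over $\Z[\frac12]$ if all stabilizers are $2$-groups.

We need two elementary remarks.
\begin{enumerate}
\item[(C1)] If a compact group acts on a chart with finite stabilizers and the quotient has negative virtual dimension, then the rational equivariant class $e(O,\s)$ vanishes. Indeed its degree exceeds the dimension of the quotient.
\item[(C2)] Let $\nu$ and $O'$ be complex bundles over $\Sigma$ with $r=\rank\nu-\rank O'\ge1$. Let $x\in H^2(\mathbb P(\nu))$ restrict to the hyperplane class on the fibers. Then $x^{r-1}e(O'\otimes\mathcal O(1))$ has integral $1$ along the fibers of $\mathbb P(\nu)\to\Sigma$.
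\end{enumerate}

\section{The Equivariant Index}\label{IndSec}

\subsection{Types}
Let $E$ be an $\tH$-bundle with structure group $SU(2)$, charge one, and limits $\alpha_\pm$. The real four-dimensional representation
\[
V=\Hom_{\mathbb H}(\alpha_-,\alpha_+)
\]
descends to a homomorphism $\varphi:H\to SO(4)=(SU(2)\times SU(2))/\pm1$. We call its conjugacy class the \emph{type} of $E$. It determines $\tH$ and $\alpha_\pm$. It also determines $E$, by obstruction theory on $Z/H$ relative to the ends. We orient $V$ so that the basic instanton on the \emph{model} $\R\times S^3$ has the standard representation of $SO(4)$ as its type.

\begin{lem}\label{degree}
Let $\varphi$ be a type. Every $H$-map $Z\to S(V)$ has degree $1$ modulo $|H|$, and $\varphi$ is fixed-point free.
\end{lem}

\begin{proof}
Consider the four-plane bundle $\Hom_{\mathbb H}(\alpha_-,E)$. Choose an invariant transverse section that is the identity near $-\infty$ and is the given map, of degree $d$, near $+\infty$. Since the charge is one, the section has $\pm(d-\varepsilon)$ zeros for a universal sign $\varepsilon$. The zeros come in free orbits, so $d\equiv\varepsilon \pmod{|H|}$. The model shows that $\varepsilon=1$.

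If $g\ne1$ fixed a unit vector, the constant map would contradict this congruence for $\langle g\rangle$.
\end{proof}

\begin{rem}\label{U2}
An invariant $U(2)$ instanton of charge one has flat determinant. So its limits have equal determinants, and rescaling the action gives a type. By Lemma \ref{degree}, the two limits have no common eigenvalue at any element lying over $g\ne1$. In particular they have no common constituent when $H\ne1$.
\end{rem}

\subsection{The Index Formula}
For a unitary $\tH$-bundle $B$, let $H^j$ be the cohomology of \eqref{cx} on all forms, invariant or not. Set
\[
\Ind(B)=H^1-H^0-H^2-\beta_--\beta_+\in R(\tH).
\]
For a Lie algebra bundle, the invariant part of this index is the virtual dimension of the unframed moduli space. For a flat bundle $\Ind(\beta)=-\beta$, and flat connections are regular and isolated. By excision, $\Ind(B)$ has dimension $2k-\rank B$, where $k$ is the charge. We identify representations with their characters.

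\begin{prop}\label{index}
At every element of $\tH$ lying over $g\ne1$,
\[
\Ind(B)=-\tfrac12(\beta_-+\beta_+)+\tfrac12\rho(g)(\beta_--\beta_+).
\]
\end{prop}

\begin{proof}
Take $D$ without closed components, and form
\[
D_+=D\cup m\{f\ge0\},\qquad D_-=m\{f\le0\}\cup(-D).
\]
Define $\Ind(D_\pm)$ for the trivial line bundle as above, subtracting $1$ for each end. The ends have the cohomology of $S^3$, so Poincar\'e duality gives
\[
\Ind(D_\pm)=H^1(D_\pm)-H^0(D_\pm)-H^+(D_\pm)=-\tfrac12\big(\chi(D_\pm)+\sign(D_\pm)+m\big)
\]
in $R(G)$. The Lefschetz number of $g$ vanishes, so the value at $g$ is $-\frac m2(1\pm\rho(g))$.

Choose two translates of $Y$ beyond which $B$ is a product, and apply excision along each. This shows that
\[
m\Ind(B)-\beta_-\Ind(D_-)-\beta_+\Ind(D_+)
\]
is a signed sum of indices over closed manifolds on which $H$ acts freely. These vanish at $g$ by the Lefschetz formula \cite{AB}.
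\end{proof}

For a type $\varphi$, put $N(\varphi)=\Ind(E)$. This virtual representation has dimension zero. Applying Proposition \ref{index} to $E$ and to $E\otimes E$ gives
\begin{equation}\label{EE}
\Ind(E\otimes E)=V+N(\varphi)(\alpha_-+\alpha_+),\qquad
\Ind(\su(E))=1+\Ind(E\otimes E).
\end{equation}

\begin{dfn}
A type $\varphi$ is \emph{linear} if $N(\varphi)=0$.
\end{dfn}

In the model, $H^0$ and $H^2$ vanish for the basic instanton on $S^4$, by irreducibility and the Weitzenb\"ock formula. So $N$ is a genuine representation of dimension zero, that is, $N=0$. Hence every fixed-point free $\varphi$ satisfies
\begin{equation}\label{rholin}
\rho_\varphi=\frac{\alpha_-+\alpha_+}{\alpha_--\alpha_+}.
\end{equation}
Consequently \emph{a type $\varphi$ is linear if and only if $\rho_\varphi=\rho|_H$}. The next lemma is a case of a theorem of Atiyah and Bott \cite{AB}. It shows that each subgroup has at most one linear type.

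\begin{lem}\label{unique}
Fixed-point free homomorphisms $\varphi,\varphi':H\to SO(4)$ with $\rho_\varphi=\rho_{\varphi'}$ are conjugate in $SO(4)$.
\end{lem}

\begin{proof}
By \eqref{rholin}, $\alpha_-\alpha'_+=\alpha_+\alpha'_-$ on lifts of any element of $H$. Let $g$ have order at least three. Let its lifts have eigenvalues $e^{\pm ia}$, $e^{\pm ib}$, $e^{\pm ia'}$, $e^{\pm ib'}$ in $\alpha_-,\alpha_+,\alpha_-',\alpha_+'$. Using all powers of $g$, we get an equality of multisets
\[
\{\pm a\pm b'\}=\{\pm b\pm a'\}\quad\text{in }\R/2\pi\Z .
\]
After changing the signs of $b$ and $a'$, we have $a+b'=b+a'$ and $a-b'=\pm(b-a')$. The plus sign would give $2(a-b)=0$, although $a-b$ is a rotation angle of $\varphi(g)$. So $a\pm b=a'\pm b'$.

Thus $\varphi$ and $\varphi'$ have the same character and are conjugate in $O(4)$. If the conjugation reverses orientation, then $\rho_\varphi=0$. Every $g\neq1$ then has a rotation angle $\pi$, so $\varphi(H)\subset\{\pm1\}$ and $\varphi=\varphi'$.
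\end{proof}

\section{The Moduli Space of Charge One}\label{One}

\subsection{The Basic Count}
Choose a finite $G$-invariant collection of at least three disjoint embedded periodic paths $\gamma_0,\gamma_1,\dots$ from $-\infty$ to $+\infty$. For an $SU(2)$ connection of charge one, put
\[
h(A)=\sum_i\hol_{\gamma_i}(A)\in V .
\]
Let $\M(1)$ be the unframed moduli space of $SU(2)$ instantons of charge one with
\[
\mu_A(0)=\tfrac12,\qquad h(A)=0 .
\]
It has virtual dimension $5-1-4=0$ and consists of irreducible connections.

The space $\M(1)$ is compact. The first condition prevents sliding to the ends. If a sequence bubbles at a point, the limit is flat away from that point. Then all but at most one of the holonomies converge to the same unit quaternion, so $h\ne0$.

The group $G$ acts on $\M(1)$, and on the chart given by a $G$-invariant net. A point fixed by $H\ne1$ determines a lift of the action up to sign, and hence a type $\varphi$. For such a connection $h(A)\in V^H=0$ automatically. So the fixed set of $H$ is the disjoint union of the compact spaces
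\[
\M(\varphi)=\{\text{invariant instantons of type $\varphi$ with }\mu_A(0)=\tfrac12\}.
\]
The fixed part of the chart is a chart for them.

If $\varphi$ is linear, then $\M(\varphi)$ has virtual dimension zero by \eqref{EE}, and we define
\[
n(\varphi)=\#\M(\varphi)\in\Z .
\]
This is well defined up to sign. We regard the type $1$ of the trivial group as linear.

\begin{prop}\label{base}
$n(1)=\pm1$.
\end{prop}

\begin{proof}
We use the collar theorem of Donaldson \cite{D1}, \cite[\S8.2]{DK}, which Taubes extended to periodic ends \cite{T}. It says that for small $\epsilon$ the instantons of charge one and scale at most $\epsilon$ are regular, and are parametrized by their center and scale in $Z\times(0,\epsilon]$. Those of scale $\epsilon$ with $\mu_A(0)=\frac12$ form a $3$-cycle $Y'$ homologous to $Y$.

Remove the instantons of smaller scale. Then $n(1)$ is the Euler number of $V$ relative to the section $h$ on $Y'$. The section $\hol_{\gamma_0}$ vanishes nowhere, so $n(1)$ is, up to sign, the degree of
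\[
(h/|h|)^{-1}\hol_{\gamma_0}:Y'\longrightarrow SU(2).
\]
This map stays in the hemisphere around $1$ unless the center is close to $\gamma_0$. Near a transverse intersection with $\gamma_0$, it is modeled on the holonomy of the basic instanton along parallel lines in $\R^4$. That map has degree $\pm1$ according to the sign of the intersection \cite{AM}. So the degree is $\pm Y\cdot\gamma_0=\pm1$.
\end{proof}

\subsection{Vanishing for Non-Linear Types}
Over a chart for $\M(\varphi)$, the family index of $\su(E)$ and the bundle $V$ split into isotypic parts under $H$. A \emph{characteristic number} of $\M(\varphi)$ is the value on the virtual class of one of the following:
\begin{enumerate}
\item[(i)] a polynomial in the Chern classes of the isotypic parts of the complexifications of these two bundles;
\item[(ii)] modulo $2$, a polynomial in the Stiefel-Whitney classes of the parts of the real index that belong to homomorphisms $H\to\{\pm1\}$.
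\end{enumerate}

\begin{prop}\label{vanish}
If $\varphi$ is not linear, all characteristic numbers of $\M(\varphi)$ vanish.
\end{prop}

\begin{proof}
Here $H\ne1$. Since $N(\varphi)$ is nonzero of dimension zero, some irreducible representation $W$ occurs in it with multiplicity $r>0$. Consider the invariant \emph{unitary} instantons on $E\oplus W$ with $\mu_A(0)=\frac12$. They have charge one, so their moduli space is compact.

A reducible solution is the sum of an irreducible instanton of charge one and a flat bundle. The flat bundle is a common summand of $\alpha_-\oplus W$ and $\alpha_+\oplus W$, so it is $W$ by Remark \ref{U2}. Modulo scalars, the stabilizers are therefore trivial or a circle.

Let $\Sigma$ be the unframed reducible locus of a chart. The equations on the determinant and on $W$ each have a single regular solution. So $\Sigma$ carries the virtual class of $\M(\varphi)$. The circle acts with weight one on the normal bundle $\nu$ and on the moving part $O'$ of $O$. The difference of their ranks is the invariant index of $\Hom(W,E)$, which is $r$.

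Removing a tubular neighborhood of $\Sigma$ leaves a chart with free action whose quotient has boundary $\mathbb P(\nu)$. By (C2), it now suffices to extend the following over this quotient: the pullbacks of our characteristic classes, and a class $x$ that restricts to the hyperplane class.

Let $\mathbb E$ be the universal bundle over the framed chart, and $\mathbb E_\pm$ its limits. A bundle on which the scalars act with weight zero descends to the quotient. At one of the two ends, the limit of $E$ does not contain $W$. There $L=\Hom_{\tH}(W,\mathbb E_\pm)$ is a line bundle of weight one. On the reducible locus, $\mathbb E-W\otimes L$ restricts to the universal bundle of rank two. So the indices of the real virtual bundle
\[
\mathfrak u(\mathbb E)-\Hom(W\otimes L,\mathbb E)
\]
extend those of $\su(E)$, up to constant representations. Similarly
\[
\Hom(\mathbb E_--W\otimes L,\ \mathbb E_+-W\otimes L)
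\]
extends $V\otimes\C$.

Suppose $|H|>2$. Then one of $\alpha_\pm$ is not scalar, so it has a constituent $W'$ of multiplicity one. Let $L'=\det\Hom_{\tH}(W',\mathbb E_\pm)$ at that end, tensored with $L^{-1}$ if $W'=W$. Then $x=\pm c_1(L'\otimes L^{-1})$ has the required property.

Suppose $|H|=2$. Then $N(\varphi)(\alpha_-+\alpha_+)=0$, so $\M(\varphi)$ has dimension zero by \eqref{EE}. The class $c_1(\det\mathbb E_+\otimes L^{-3})$ restricts to $\pm2$ times the hyperplane class. We get $2^{r-1}\#\M(\varphi)=0$ in $\Z$, which suffices.
\end{proof}

\subsection{Induction Modulo a Prime}

\begin{prop}\label{modp}
Let $H$ be a normal subgroup of prime index $p$ in $H_1\subset G$. Suppose that $H$ has a linear type $\varphi$ with $n(\varphi)\not\equiv0\pmod p$. Then $H_1$ has a linear type $\psi$, and $n(\psi)\not\equiv0\pmod p$.
\end{prop}

\begin{proof}
By Lemma \ref{unique}, the group $H_1/H$ acts on $\M(\varphi)$ and on its chart. It preserves the orientation if $p$ is odd. The fixed set is the union of the $\M(\psi)$ over the types $\psi$ of $H_1$ that extend $\varphi$.

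Apply the localization theorem in $\Z/p$-equivariant cohomology with $\mathbb F_p$ coefficients \cite[Chapter III]{tD} to $e(O,\s)$. It gives
\[
n(\varphi)\equiv\sum_\psi\big\langle e(\nu_\psi)^{-1},[\M(\psi)]\big\rangle\pmod p .
\]
Here $\nu_\psi$ is the moving part of the virtual tangent bundle. It consists of the parts of the index of $\su(E)$ belonging to the nontrivial characters of $H_1/H$, minus $V$ if $H=1$.

Each term is a characteristic number. (When $|H_1|=2$, it is just the count modulo $2$.) By Proposition \ref{vanish}, only a linear type can contribute. There is at most one, and its contribution is a unit times $n(\psi)$.
\end{proof}

\section{The Moduli Space of Charge Two}\label{Two}

Proposition \ref{modp} gives no control at the other primes. The following theorem supplies it.

\begin{thm}\label{quad}
Let $\varphi$ be a linear type of $H$.
\begin{enumerate}
\item[\upshape(I)] If $H$ is cyclic of order at least three, then $n(\varphi)^2=\pm n(\varphi)$.
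\item[\upshape(II)] If $H$ is the quaternion group $Q_8$ and $H'\subset H$ has order four, then $n(\varphi)$ divides $n(\varphi|_{H'})$ in $\Z[\frac12]$.
\end{enumerate}
\end{thm}

The proof has two parts, Propositions \ref{diag} and \ref{sep}, which compute the same number in two ways.

\subsection{The Set-Up}
Let $E$ have type $\varphi$, and let $\sigma$ be its quaternionic structure. Put $B=E\oplus E$, with limits $\beta_\pm=\alpha_\pm\oplus\alpha_\pm$.

In case (I) the structure group is $Sp(2)$, and we set $H'=H$ and $J=\sigma$. Every centralizer $\Gamma(\beta)$ is connected of positive dimension.

In case (II), $\varphi$ takes values in one factor $SU(2)$. So $Q_8=\langle\mathbf i,\mathbf j\rangle$ acts on $E$, with one limit trivial and the other the irreducible representation $Q$ of dimension two. The two ends play symmetric roles in what follows, so we assume that $\alpha_-=Q$ and $\alpha_+$ is trivial. Take $H'=\langle\mathbf i\rangle$.

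We now use the structure group $SU(4)$ and change the action on $B$. The element $\mathbf i$ acts as before, while $\mathbf j$ acts by the antiunitary map $J=\sigma\mathbf j$. Thus
\[
J\mathbf iJ^{-1}=\mathbf i^{-1},\qquad J^2=-\mathbf i^2 .
\]
In any representation $\beta$ satisfying these relations, $J$ preserves the eigenspaces of $\mathbf i$. It is a quaternionic structure on those with eigenvalue $\pm1$, and a real structure on those with eigenvalue $\pm i$. Hence
\begin{equation}\label{cent}
\Gamma(\beta)=Sp(a)\times Sp(b)\times S(O(c)\times O(d)),\qquad 2a+2b+c+d=4 .
\end{equation}
This always has positive dimension. In particular $\Gamma_-=S(O(2)\times O(2))$ and $\Gamma_+=Sp(2)$.

At a direct sum $E_1\oplus E_2$ of $SU(2)$ bundles, the Lie algebra bundle in case (I) is
\begin{equation}\label{Lie}
\su(E_1)\oplus\su(E_2)\oplus(E_1\otimes E_2)_\R ,
\end{equation}
where the last summand is the real form, of rank four. In case (II) there are two more summands, $\chi$ and $\chi\otimes(E_1\otimes E_2)_\R$, where $\chi$ is the sign character with kernel $H'$.

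By \eqref{EE}, the invariant index for $B$ is $2$ in both cases, and the mixed summands have index zero. In case (II), the non-identity component of $\Gamma_-$ contains the limit of the automorphism $(1,-1)$ of $E\oplus E$. This acts by $-1$ on summands of index zero, so it preserves the orientation. Together with Lemma \ref{orient}, this orients the unframed problem.

For $s\ge0$, let $\N_s$ be the moduli space of invariant instantons on $B$ with
\begin{equation}\label{pos}
\mu_A(-s)=\tfrac12,\qquad\mu_A(s)=\tfrac32 .
\end{equation}
Clearly $\N_0$ is empty. There are no bubbles, since $|H|\ge3$. For bounded $s$, the conditions \eqref{pos} prevent any charge from sliding to the ends. So $\bigcup_{s\le\ell}\N_s$ is compact.

\subsection{The Link of the Diagonal}

\begin{prop}\label{diag}
For large $\ell$, the stabilizers on $\N_\ell$ are finite and
\[
\#\N_\ell=\pm\tfrac12\,n(\varphi|_{H'}).
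\]
\end{prop}

\begin{proof}
Suppose that an instanton on $B$ has a nonzero invariant parallel section $\xi$ of the Lie algebra bundle. The eigenbundles of $\xi$ are $H'$-invariant, and $J$ exchanges those with opposite eigenvalues. None of them is flat, because $\beta_\pm$ have no common constituent over $H'$. Therefore
\[
B=E'\oplus JE',
\]
where $E'$ has rank two and charge one.

We claim that the limits $\alpha'_\pm$ of $E'$ are the restrictions of $\alpha_\pm$. In case (II) this holds because $J$ preserves the eigenspaces of $\mathbf i$. In case (I), write $\alpha_-=a\oplus\bar a$ and $\alpha_+=b\oplus\bar b$. Each of $\alpha'_\pm$ is either $\alpha_\pm$ or scalar, and the two have the same determinant by Remark \ref{U2}. If both were scalar, their ratio would be a faithful character of $H$ of order at most two. So one of them is $\alpha_\pm$. Then both have determinant one, and the claim follows.

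Hence $E'$ is an $SU(2)$ instanton of type $\varphi|_{H'}$. Conversely, each such $E'$ gives an instanton on $B$. In case (II), the sign of the volume form is fixed by the limit $\beta_+$.

The identity component of the stabilizer is a circle. This is clear if $E'\not\cong JE'$. Otherwise the stabilizer is the subgroup of $U(2)$ commuting with $J$, which is $O(2)$ or $Sp(1)$. In case (I) it is $O(2)$, because $E'$ is quaternionic. In case (II) it is $O(2)$, because it embeds in $\Gamma_-$.

The instantons $E'$ form a compact set modulo translation. So these solutions occur only for bounded $s$.

Take a chart for $\bigcup_{s\le\ell}\N_s$. Let $\Sigma$ be the unframed space of points with a circle in their stabilizer, together with an orientation of that circle. It is a chart for the $H'$-invariant $U(2)$ instantons $E'$ satisfying
\[
\mu(-s)=\tfrac12-c,\qquad\mu(s)=\tfrac12+c,
\]
where $c=\frac14$ and $s$ is variable. Deform $c$ to $0$, allowing $s\in\R$. Since $\mu'>0$, the conditions become $s=0$ and $\mu(0)=\frac12$. So the count of $\Sigma$ is $\pm n(\varphi|_{H'})$.

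Modulo $\pm1$, the circle acts with weight one on the normal bundle $\nu$ and on the moving part $O'$ of $O$. The invariant index of $\mathfrak u(E')$ is $1-1=0$, and the total index is $2$. Hence $\rank_\C\nu-\rank_\C O'=1$.

The link of the singular locus is the orbifold $\mathbb P(\nu)/(\Z/2)$, where $\Z/2$ reverses the orientation of the circle. By (C2) its count is $\pm\frac12n(\varphi|_{H'})$. The complement of a tubular neighborhood is an oriented cobordism from the link to $\N_\ell$.
\end{proof}

\subsection{Counting at Large Separation}
For each conjugacy class of representations $\beta$, let $U_1^\beta$ be a chart for the instantons of charge one from $\beta_-$ to $\beta$ with $\mu(0)=\frac12$. Let $U_2^\beta$ be a chart for those from $\beta$ to $\beta_+$. By Theorem \ref{glue}, for large integers $\ell$,
\begin{equation}\label{sum}
\#\N_\ell=\sum_\beta\pm\,\#\big((U_1^\beta\times U_2^\beta)/(\Gamma_-\times\Gamma(\beta)\times\Gamma_+)\big).
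\end{equation}
Each term has the product orientation, and there is one sign for each $\beta$.

\begin{prop}\label{sep}
For large integers $\ell$, we have $\#\N_\ell=\pm\frac12n(\varphi)^2$ in case \textup{(I)}, and $\#\N_\ell\in n(\varphi)\Z[\frac12]$ in case \textup{(II)}.
\end{prop}

\begin{proof}
Put $\beta_0=\alpha_-\oplus\alpha_+$.

\emph{Step 1: the stabilizers.} Suppose that an instanton of charge one has a nonzero invariant parallel section $\xi$. The eigenbundles with nonzero eigenvalue come in pairs of equal charge, so they are flat. Hence the instanton is the sum of two invariant bundles of rank two, one of charge one and one flat. We call it \emph{split}. All other instantons have finite stabilizer.

In case (I), a split first piece requires $\beta=\alpha'\oplus\alpha_-$, where $\alpha'$ and $\alpha_-$ have no common constituent. A split second piece likewise requires $\beta=\alpha''\oplus\alpha_+$. Both can occur only for $\beta=\beta_0$.

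In case (II), the first piece is never split. Its flat summand would have the form $L\oplus JL$, so $\mathbf i$ would act on it by a scalar $\pm i$. On the other summand, $\mathbf i$ would have eigenvalues $(\mp i,\mp i)$ at $-\infty$. By Remark \ref{U2} it would have eigenvalues $(1,-1)$ at $+\infty$. This is impossible, since $J$ is quaternionic on those eigenspaces.

If the second piece is split in case (II), its flat summand is $\alpha_+$. Composing $J$ with the quaternionic structure of the other summand gives an ordinary action of $Q_8$ with trivial limit at $+\infty$. By Lemma \ref{degree} its type is $\varphi$, so $\beta=\beta_0$.

\emph{Step 2: the terms with $\beta\ne\beta_0$ vanish.} If neither piece can be split, two copies of $\Gamma(\beta)$ act on $U_1^\beta\times U_2^\beta$, one on each factor, with finite stabilizers.

Suppose that only one piece can be split, say the first, in case (I). Then $\Gamma(\beta)=\Gamma(\alpha')\times\Gamma(\alpha_-)$, and the stabilizer of a split instanton is $\{\pm1\}\times\Gamma(\alpha_-)$. So we can let a second copy of $\Gamma(\alpha')$ act on the first factor alone, and the stabilizers are still finite.

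In either situation, the group in \eqref{sum} is contained in a group of larger dimension that acts with finite stabilizers. By (C1) the equivariant Euler class vanishes.

\emph{Step 3: the term with $\beta=\beta_0$.} The split second pieces are the sums $E\oplus\alpha_+$ with $E\in\M(\varphi)$. Their stabilizer is $S_2=\{\pm1\}\times\Gamma(\alpha_+)$, where $\Gamma(\alpha_+)$ is $U(1)$ or $SU(2)$. By \eqref{Lie}, the deformation complex there has three parts.
\begin{enumerate}
\item[(a)] The part $\su(E)$, together with the condition on $\mu$, is the deformation problem of $\M(\varphi)$.
\item[(b)] The flat part is regular and has no deformations.
\item[(c)] The mixed part is complex linear, through a circle in $\Gamma(\alpha_+)$. Its index is zero as a virtual representation of $S_2$, because $N(\varphi)=0$.
\end{enumerate}

Make a $C^1$-small equivariant perturbation of the section on $U_2^{\beta_0}$ in two stages. First make it transverse on the stratum with stabilizer $S_2$. Then, using (c), make its normal derivative invertible at the finitely many zero orbits in that stratum.

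By (b) and (c), the normal directions contribute the same sign at each of these orbits. By (a), their signed number is therefore $\pm n(\varphi)$. By (b), the remaining zeros have finite stabilizers. They form a compact set of virtual dimension $-\dim S_2<0$, so they contribute nothing by (C1). Thus
\[
\#\N_\ell=\pm\,n(\varphi)\cdot\#\big(U_1^{\beta_0}/(\Gamma_-\times S_2)\big).
\]

In case (II), a stabilizer on $U_1^{\beta_0}$ is finite, and has index at most two in the unitary group of a product of real, complex and quaternionic matrix algebras. So it is a $2$-group, and the last factor lies in $\Z[\frac12]$.

In case (I), perturb the section on $U_1^{\beta_0}$ in the same way. This leaves $\pm n(\varphi)$ orbits with stabilizer $S_1=\Gamma(\alpha_-)\times\{\pm1\}$. We have $S_1S_2=\Gamma(\beta_0)$, and $S_1\cap S_2$ has order two modulo scalars. So each orbit contributes $\frac12$, with its sign.
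\end{proof}

Comparing Propositions \ref{diag} and \ref{sep} proves Theorem \ref{quad}.

\section{Geometrization up to Homotopy}\label{Pf}

Recall that a group is \emph{$2$-hyperelementary} if it is an extension of a $2$-group by a normal cyclic group of odd order. We write $\varphi_H$ for the linear type of $H$, when it exists. It restricts to the linear types of the subgroups of $H$.

\begin{prop}\label{sub}
Every $2$-hyperelementary subgroup of $G$ has a linear type. So does every subgroup of the form $Q_8\rtimes\Z/3^k$.
\end{prop}

\begin{proof}
First, each cyclic subgroup $C$ of odd order has a linear type with $n=\pm1$. For $C=1$ this is Proposition \ref{base}. In general, apply Proposition \ref{modp} inductively to a subgroup of prime index. This gives a linear type with $n\ne0$, and Theorem \ref{quad}(I) gives $n=\pm1$.

Repeated use of Proposition \ref{modp} with $p=2$ now shows that each $2$-hyperelementary subgroup has a linear type with $n$ odd.

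For $\Z/4$, Theorem \ref{quad}(I) improves this to $n=\pm1$. For $Q_8$, Theorem \ref{quad}(II) then shows that the odd integer $n$ is a unit in $\Z[\frac12]$, so $n=\pm1$. Finally, apply Proposition \ref{modp} with $p=3$, $k$ times.
\end{proof}

\begin{prop}\label{glob}
There is a fixed-point free $\varphi:G\to SO(4)$ with $\rho_\varphi=\rho$.
\end{prop}

\begin{proof}
It suffices to find $\varphi$ whose restriction to each cyclic subgroup $C$ is conjugate to $\varphi_C$.

Two distinct involutions would generate a dihedral group. Such a group is $2$-hyperelementary but has no fixed-point free representation. So $G$ has at most one involution. By Milnor's list \cite[Theorems 2 and 3]{Mi} of such groups with period dividing $4$, either $G$ is $2$-hyperelementary, or $G=G_0\times\Z/m$ with $m$ prime to $|G_0|$ and $G_0$ one of the three kinds below. The first possibility is covered by Proposition \ref{sub}.

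In the remaining cases the Sylow $2$-subgroup is generalized quaternion. A fixed-point free representation of a binary dihedral group takes values in one factor $SU(2)$. Call the factor that contains the Sylow $2$-subgroup the \emph{left} factor. Then all binary dihedral subgroups have types in the left factor, because all elements of order four do. An element of odd order that centralizes such a subgroup lies in the right factor, in any type in which both occur.

\emph{Case 1: $G_0=P''_{48r}$ with $r>1$ odd.} This group contains $\Z/r\rtimes Q_{16}$, where $Q_8$ centralizes $\Z/r$ and the other elements invert it. This subgroup has a linear type. In it $Q_{16}$ lies in the left factor and $\Z/r$ in the right factor, so they commute. This is a contradiction, and the case does not occur.

\emph{Case 2: $G_0$ is binary octahedral or binary icosahedral.} Every $x\in G_0$ lies in a binary dihedral subgroup $D_x$, and $D_x\times\Z/m$ is $2$-hyperelementary. So the linear type of $\langle x\rangle\times\Z/m$ is a pair $(l_x,r)$. Here $l_x:\langle x\rangle\to SU(2)$ is faithful and $r=\varphi_{\Z/m}$.

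The representation $l_x$ is unique up to conjugacy unless $x$ has order $5$, $8$ or $10$. In the octahedral case the cyclic subgroups of order $8$ are all conjugate. In the icosahedral case the same holds for those of order $10$, which contain all elements of order $5$. Such a subgroup has two faithful representations in $SU(2)$, and they extend to the two Galois conjugate embeddings $G_0\to SU(2)$. Choose the embedding $l$ that matches $l_x$ there, and put $\varphi=(l,r)$.

\emph{Case 3: $G_0=Q_8\rtimes\langle x\rangle$, where $x$ has order $3^k$ and acts nontrivially.} The group $L=\langle x\rangle\times\Z/m$ is cyclic of odd order. So $\varphi_L$ lifts uniquely to a pair $(l,r)$ of representations in $SU(2)$.

The subgroup $C=\langle x^3\rangle\times\Z/m$ is central, and $Q_8\times C$ has a linear type. Hence $l$ is trivial on $C$. By Proposition \ref{sub}, $G_0$ also has a linear type. In it, $l(x)$ induces an automorphism of order three of $Q_8\subset SU(2)$. So $l(x)$ has order three.

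Let $\hat l:G\to G/C\subset SU(2)$ be the binary tetrahedral representation. Let $\hat r$ be the composite of $G\to G/Q_8=L$ with $r$. Then $\varphi=(\hat l,\hat r)$ restricts to the linear types of $Q_8\times C$ and of $\{\pm1\}\times L$. Every element of $G$ is conjugate into one of these two subgroups.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Proposition \ref{glob} gives $\varphi$, and Lemma \ref{unique} gives its uniqueness.

By obstruction theory there are $G$-maps $Z\to S^3$, where $G$ acts on $S^3$ through $\varphi$. Since $H^3(Z/G;\Z)=\Z$ injects into $H^3(Z;\Z)$ with index $|G|$, these maps are classified by their degrees, which form a residue class modulo $|G|$.

Each Sylow subgroup is cyclic or generalized quaternion, so $\varphi$ restricts to its linear type. By Lemma \ref{degree}, the residue class is $1$ modulo the order of each Sylow subgroup. So there is a $G$-map $\Phi:Z\to S^3$ of degree one. It induces a homotopy equivalence $Z/G\simeq S^3/\varphi(G)$.

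Let $\tau$ generate the factor $\Z$ in \eqref{hyp}, and let $\varepsilon=\pm1$ be its orientation character. It preserves the ends of $Z$. So it has degree $\varepsilon$ on $H_3(Z)$, and $\rho\circ\theta=\varepsilon\rho$. By Lemma \ref{unique} there is $T\in O(4)$ with $\det T=\varepsilon$ and $\varphi\circ\theta=T\varphi T^{-1}$.

The $G$-maps $\Phi$ and $T^{-1}\Phi\tau$ have the same degree, so they are equivariantly homotopic. The manifold $M$ is homotopy equivalent to the mapping torus of $\tau$ on $Z/G$. It is therefore homotopy equivalent to the mapping torus of $T$ on $S^3/\varphi(G)$.
\end{proof}

\section{Applications}\label{App}

\begin{proof}[Proof of Corollary \ref{Cor1}]
(i) The proper subgroups of $G$ are $Q_8$ and cyclic groups. Every Swan complex of a cyclic group is homotopy equivalent to a lens space. Since $7\equiv-1\pmod 8$, the cover with group $Q_8$ is homotopy equivalent to $S^3/Q_8$.

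Up to conjugacy in $O(4)$, the group $G$ has only one fixed-point free representation. So the linear $k$-invariants are $\pm1$ times that of $S^3/G$, and they are preserved by automorphisms. If $S^1\times P$ had the homotopy type of a smooth manifold, Theorem \ref{Main} would give $7\equiv\pm1\pmod{24}$.

(ii) Let $\varphi$ have weights $(a,b)$. An isometry induces multiplication by $u$ exactly when $\{\pm ua,\pm ub\}=\{\pm a,\pm b\}$. Since $u\not\equiv\pm1$, this means $b\equiv\pm ua$. So the space form is $L(m,u)$, and it does have such an isometry. For $m>2$, a self-homotopy equivalence of a lens space is determined by its action on the fundamental group. So the mapping torus is unique up to homotopy equivalence.

(iii) The conditions \eqref{hyp} depend only on the homotopy type, so this follows directly from Theorem \ref{Main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor2}]
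Apply Theorem \ref{Main} to the product with a circle, and pass to the infinite cyclic covers.
\end{proof}

\appendix
\section{The Gluing Theorem}

We prove formula \eqref{sum}. On cylindrical necks this kind of gluing is standard \cite[Chapter 4]{D3}. We give the argument because our necks are only periodic and our moduli spaces need not be regular.

Keep the notation of Section \ref{Two}. The group $\Gamma(\beta)$ acts freely on $U_1^\beta\times U_2^\beta$. Let $U_\infty$ be the disjoint union of the quotients, with the section $\s_\infty$.

Translate the nets for the first piece by $t^{-\ell}$, and those for the second by $t^{\ell}$. We may use the same nets for all $\beta$. Let $U_\ell$ be the space of framed regular solutions of \eqref{thick} on $B$ for the union of the translated nets, with the section
\[
\s_\ell=\big(o_1,\ \mu(-\ell)-\tfrac12,\ o_2,\ \mu(\ell)-\tfrac32\big).
\]
We trivialize the bundles $O$ by parallel transport from $-\infty$ along fixed paths.

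\begin{thm}\label{glue}
Let $U'\subset U_\infty$ be a relatively compact invariant open set containing $\s_\infty^{-1}(0)$. For large $\ell$ there are $(\Gamma_-\times\Gamma_+)$-equivariant open embeddings $\psi_\ell:U'\to U_\ell$ with the following properties.
\begin{enumerate}
\item[\upshape(i)] The image contains the framed moduli space of $\N_\ell$.
\item[\upshape(ii)] The sections $\s_\ell\circ\psi_\ell$ converge uniformly to $\s_\infty$.
\item[\upshape(iii)] For a suitable choice of nets and of $U'$, the map $\psi_\ell$ multiplies the product orientation near the zero set by a sign that depends only on $\beta$ and $\ell$.
\end{enumerate}
\end{thm}

\begin{proof}
\emph{Step 1: holonomy coordinates.} Take two paths from $-\infty$ to $+\infty$, one for each piece, that agree with $\gamma_0$ outside a compact set. The product of their holonomies is a $K$-valued function on $U_\infty$. For large $\ell$, the concatenated path gives a function on the framed connections on $B$.

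A framed connection is determined by its holonomies. So these functions, together with $o$, separate points and tangent vectors of $U_\infty$. Finitely many of them embed a neighborhood of the closure of $U'$ equivariantly in $K^r\times O$. Composing the corresponding functions on $B$ with the nearest point projection gives maps $\Psi_\ell$ to $U_\infty$. They are defined whenever the holonomies are close to the image.

\emph{Step 2: splicing.} Represent a point $u\in U_\infty$ by $(A_1,o_1,A_2,o_2)$. Translate the pieces to $f=-\ell$ and $f=\ell$. On the neck between them, write $A_i=d+a_i$ on $Z\times\beta$.

Let $\chi_1(f)$ be a cut-off function equal to $1$ for $f\le\ell/2$ and to $0$ for $f\ge\ell/2+1$. Put $\chi_2(f)=\chi_1(-f)$ and
\[
S(x_1,x_2)=\chi_1x_1+\chi_2x_2 .
\]
Let $R_\ell(u)$ be the connection that equals $d+S(a_1,a_2)$ on the neck and $A_i$ elsewhere, together with $(o_1,o_2)$.

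All norms on $B$ use the weight $w=e^{\delta\left||f|-\ell\right|}$. With this weight, $S$ is uniformly bounded. Write $\partial\xi$ for the infinitesimal gauge action at $R_\ell(u)$. Integrating from $-\infty$ gives $\|\xi\|_{C^1}\le C\|\partial\xi\|$.

Using local coordinates on $U_\infty$ near $u$, define
\[
\mathfrak F_\ell(A,o)=\big(F_A^+-\lambda_A(o),\ \Psi_\ell(A,o)\big).
\]
On a ball of fixed radius about $R_\ell(u)$, its first two derivatives are bounded uniformly in $\ell$.

Let $L_\ell$ be the derivative at $R_\ell(u)$. Let $L_\infty$ be the corresponding operator for the pair of pieces. It is surjective. Its kernel consists of the infinitesimal actions of pairs $(\xi_1,\xi_2)$ that decay at the outer ends and tend to a common element $c$ of the Lie algebra of $\Gamma(\beta)$ at the inner ends.

The terms involving $d\chi_i$ are $O(e^{-\delta\ell})$. Each $a_i$ tends uniformly to zero on the support of the other cut-off function. Hence
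\[
\mathfrak F_\ell(R_\ell(u))\to(0,u),\qquad\|L_\ell S-SL_\infty\|\to0 .
\]
Cut a self-dual form at $f=0$, solve on the two pieces, and splice. This shows that $L_\ell$ has a uniformly bounded right inverse.

\emph{Step 3: if $x_\ell$ is bounded and $L_\ell x_\ell\to0$, then $x_\ell=\partial\xi_\ell+o(1)$ for some $\xi_\ell$.}

Put $\chi=\chi_1\chi_2$. Up to $o(1)$, the form $d^+(\chi x_\ell)$ is a bounded form supported near $f=\pm\ell/2$. The operator $P$ of Section \ref{Inv} is bounded for weights of slope $2\delta$. So $Pd^+(\chi x_\ell)$ is bounded, and tends to zero on $|f|\le\ell/4+1$.

The difference $\chi x_\ell-Pd^+(\chi x_\ell)$ decays at both ends and is killed by $d^+$. It is therefore closed, and equal to $d\eta$ for some $\eta$. Normalize $\eta$ to have mean zero on $|f|\le1$, which makes it invariant. Integrating outwards gives $|\eta|\le C/w$ on $|f|\le\ell/4+1$.

Cut off $\eta$ near $|f|=\ell/4$ and subtract its infinitesimal action. After this, $x_\ell$ is still bounded, and it tends to zero on $|f|\le\ell/4$.

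Now cut $x_\ell$ near $f=0$. This writes it as $S(x_1,x_2)$ with $(x_1,x_2)$ bounded and $L_\infty(x_1,x_2)\to0$. So $(x_1,x_2)$ is within $o(1)$ of the action of a bounded pair $(\xi_1,\xi_2)$ with common limit $c$. The section equal to $c+S(\xi_1-c,\xi_2-c)$ on the neck, and to $\xi_i$ elsewhere, proves the claim.

\emph{Step 4: existence and uniqueness.} By Step 2 and the implicit function theorem, there is a solution of $\mathfrak F_\ell=(0,u)$ at distance $o(1)$ from $R_\ell(u)$.

By Step 3 there is a constant $C$ such that, for large $\ell$, every $x$ admits a $\xi$ with
\[
\|x-\partial\xi\|\le\tfrac14\|x\|+C\|L_\ell x\| .
\]
Let $v,v'$ be solutions of \eqref{thick} within $\epsilon$ of $R_\ell(u)$, with the same value of $\Psi_\ell$. Then $x=v'-v$ satisfies $\|L_\ell x\|\le C\epsilon\|x\|$. For small $\epsilon$, a gauge transformation $e^{\pm\xi}$ therefore halves the distance between $v$ and $v'$. Iterating, we see that they are gauge equivalent.

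The constants are locally uniform in $u$. Changing the representative of $u$ changes $R_\ell(u)$ by a gauge transformation and $o(1)$. So the solutions define a map $\psi_\ell$ near the closure of $U'$. It is equivariant by uniqueness. It is a local inverse of $\Psi_\ell$, and hence an open embedding. Property (ii) is clear from the construction.

\emph{Step 5: all instantons are obtained.} Consider framed points of $\N_\ell$ with $\ell\to\infty$. By \eqref{pos}, a subsequence converges to a chain of two instantons of charge one, positioned at $\mp\ell$.

Use the gauges of Lemma \ref{decay} on the neck and on the ends. In them the connection forms decay away from the two pieces at the rate $2\delta$, while $w$ grows at the rate $\delta$. By dominated convergence, the distance from the sequence to $R_\ell(u)$ tends to zero, where $u\in\s_\infty^{-1}(0)$ is the limit. By Step 4 the sequence eventually lies in the image of $\psi_\ell$. This proves (i).

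\emph{Step 6: signs.} For (iii) it suffices to arrange that the zero set in each $U_i^\beta$ lies in one component, and to let $U'$ contain connecting paths. Since $K$ is simply connected, the limits and the charge determine the bundle. So the framed configuration space is connected.

The zero set meets finitely many components. Join instantons in two of them by a path $A_s$ of smooth connections. Enlarge the net so that the linearization of \eqref{thick} at $(A_s,0)$ is surjective for all $s$.

Next add a second, very fine net, whose bump functions form a partition of unity on a large compact set. Let $o_s$ consist of the values of $F_{A_s}^+$ at its points. Both $F^+_{A_s}-\lambda_{A_s}(o_s)$ and the derivative of $\lambda_A(o_s)$ with respect to $A$ can be made as small as we like. The implicit function theorem then corrects $(A_s,o_s)$ to a path of regular solutions with the same endpoints.
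\end{proof}

\end{document}
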